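\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{defi}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\cL}{\mathcal L}
\newcommand{\cC}{\mathcal C}
\newcommand{\wto}{\rightharpoonup}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Var}{Var}

\title{Weak Solutions of the Compressible Navier--Stokes Equations:\\
A short proof for non-monotone pressure and anisotropic viscosity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give one short proof of the two theorems of {\sc D.~Bresch} and {\sc P.--E.~Jabin} on global weak solutions of the barotropic Navier--Stokes equations, the first for {\it non-monotone pressure laws} and the second for {\it anisotropic viscous stress tensors}. The proof works on the weak limit, and uses no doubling of variables, transported weights or maximal functions. It rests on a Gronwall lemma localized where the limit density is bounded, and on the fact that the oscillations of the pressure have an integrable variance. The same argument removes the smallness condition on the anisotropy and the growth condition on the derivative of the pressure, and it treats both difficulties together.

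\medskip
\noindent{\bf Keywords.} Compressible Navier--Stokes, weak solutions, non-monotone pressure, anisotropic viscosity, effective flux, Young measures.

\medskip
\noindent{\bf AMS classifications.} 35Q30, 35D30, 76N10.
\end{abstract}

\tableofcontents

\section{Introduction}

Global weak solutions for viscous fluids were first constructed by {\sc J.~Leray} \cite{Le} in the incompressible case. The compressible theory is due to {\sc P.--L.~Lions} \cite{Li} and was extended by {\sc E.~Feireisl}, {\sc A.~Novotn\'y} and {\sc H.~Petzeltov\'a} \cite{FNP}. For a barotropic fluid with density $\rho$, velocity $u$ and viscous operator $\cL$, the equations are
\begin{equation}\label{NS}
\left\{\begin{aligned}
&\partial_t\rho+\dv(\rho u)=0,\\
&\partial_t(\rho u)+\dv(\rho u\otimes u)+\cL u+\nabla P(\rho)=\rho f.
\end{aligned}\right.
\end{equation}
The classical theory needs $\cL$ to be isotropic and $P$ to be increasing, at least for large densities. In \cite{BJ}, {\sc D.~Bresch} and {\sc P.--E.~Jabin} proved existence in two further cases:
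\begin{itemize}
\item isotropic viscosity, with a non-monotone pressure whose derivative has a polynomial bound;
\item slightly anisotropic viscosity, with a pressure which increases for large densities.
\end{itemize}
Their proof propagates a modulus of continuity for the density. It doubles the space variable, introduces weights transported by the flow, and relies on maximal functions and Littlewood--Paley estimates. The later presentations that we know of \cite{BJ2,BJW,CMZ} keep this structure.

We show that both theorems follow from a direct study of the weak limit, in the manner of {\sc Lions}, once two observations are added. First, a Gronwall inequality for the defect is needed only on the sets $\{\rho\le R\}$, and its coefficient may depend on $R$ in any way. This takes care of the pressure law. Second, the variance of the oscillations of the pressure is integrable, although no $L^2$ bound on the pressure itself is available. The non-local term created by the anisotropy can then be treated in $L^2$, where it has a sign.

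The article is organized as follows.
\begin{itemize}
\item Section \ref{s:classical} lists the standard tools and recalls where the classical argument stops.
\item Section \ref{s:results} states the results and compares them with earlier work.
\item Section \ref{s:method} proves the localized Gronwall lemma and illustrates it in the isotropic case.
\item Section \ref{s:stab} states the stability theorem, which is proved in Sections \ref{s:tech} and \ref{s:proof}.
\item Section \ref{s:approx} constructs the approximate solutions and concludes.
\end{itemize}
No result of \cite{BJ} is used. References to its sections and statements follow the arXiv version.

\section{The classical theory and its limitations}\label{s:classical}

\subsection{Notations and standard tools}

We work on $\Pi^d=\R^d/\mathbb Z^d$ with $d\ge2$. The time $T<\infty$ is arbitrary, $\Omega_T=(0,T)\times\Pi^d$, and $\iint$ is the integral over $\Omega_T$. Spaces written without subscripts $t,x$ are taken over $\Omega_T$; in particular $W^{-1,r}$ is a {\it space-time} Sobolev space. Equations with initial data are tested against $C_c^\infty([0,T)\times\Pi^d)$. We write $a\wedge b=\min(a,b)$. Homogeneous Fourier multipliers, such as $\Delta^{-1}$, are set to zero on constants.

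\medskip
\noindent{\bf (A) Multipliers} (Mikhlin's theorem and transference, \cite{Gr}). Let $1<r<\infty$. Let $m(t,\xi)$ be homogeneous of degree $0$ in $\xi$, with $m$ and $\partial_tm$ smooth on $|\xi|=1$ uniformly in $t$. The corresponding multiplier in $x$ is bounded on $L^r_x$, hence on $L^r$ and $W^{1,r}_0$, and by duality on $W^{-1,r}$. On $\R\times\Pi^d$, the operator $(1-\Delta-\partial_t^2)^{-1}$ is bounded from $W^{j,r}$ to $W^{j+2,r}$ for $j=-1,0$.

\medskip
\noindent{\bf (B) Compact embeddings.} The embedding $L^r\subset W^{-1,r}$ is compact, and so is $L^1\subset W^{-1,r}$ if $1<r<1+1/d$. We use the Aubin--Lions lemma in the following form. If $g_k\wto g$ in $L^2_tL^m_x$ with $m>2d/(d+2)$, and each Fourier coefficient of $g_k$ is bounded in $W^{1,1}(0,T)$, then $g_k\to g$ in $L^2_tH^{-1}_x$. (Each mode converges in $L^2(0,T)$, and the high modes are uniformly small because $L^m_x\subset H^{-1}_x$ is compact.) If also $u_k\wto u$ in $L^2_tH^1_x$, then $\iint g_ku_k\varphi\to\iint gu\varphi$ for $\varphi\in C^\infty([0,T]\times\Pi^d)$.

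\medskip
\noindent{\bf (C) Renormalization} (\cite{DL}, \cite[Vol.~1, Lemma 2.3]{Li}). Let $g\mapsto g^h$ be a mollification in $x$. If $g\in L^2$ and $u\in L^2_tH^1_x$, then $\dv(g^hu)-\dv(gu)^h\to0$ in $L^1$. Consequently, if $0\le\rho\in L^2$ solves $\partial_t\rho+\dv(\rho u)=\alpha\Delta\rho$ with $\alpha=0$ and datum $\rho^0$, then
\begin{equation}\label{renorm}
\partial_tb(\rho)+\dv(b(\rho)u)+\big(\rho b'(\rho)-b(\rho)\big)\dv u=\alpha\Delta b(\rho)-\alpha b''(\rho)|\nabla\rho|^2,
\end{equation}
with datum $b(\rho^0)$, for every $b\in C^1([0,\infty))$ with $b'$ bounded. For $\alpha>0$ the same identity follows from the usual chain rule if, in addition, $\nabla\rho$ and $\rho u$ are in $L^2$ and $b'$ is Lipschitz.

\medskip
\noindent{\bf (D) Young measures} (\cite{Ba}). Let $\rho_k\ge0$ be bounded in $L^p$, $p>1$. There are a subsequence and probability measures $\nu=\nu_{t,x}$ on $[0,\infty)$ such that
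\[
g(\rho_k)\wto\ov g:=\int g(s)\,d\nu(s)\quad\text{in }L^r
\]
whenever $g$ is continuous and $g(\rho_k)$ is bounded in $L^r$, $1<r<\infty$. The weak limit $\rho$ of $\rho_k$ is the mean of $\nu$. If $\nu$ is almost everywhere a Dirac mass, then $\rho_k\to\rho$ in $L^r$ for all $r<p$. We set
\[
\Var(g)=\frac12\int\!\!\int\big(g(s)-g(s')\big)^2d\nu(s)\,d\nu(s')=\inf_{c\in\R}\int(g-c)^2d\nu\in[0,\infty].
\]

\subsection{Where the method of {\sc Lions} and {\sc Feireisl} stops}

Consider a weakly convergent sequence of solutions $(\rho_k,u_k)$. Given $b$, put $Q(s)=sb'(s)-b(s)$ and denote by $\ov{Q\dv u}$ the weak limit of $Q(\rho_k)\dv u_k$. By \eqref{renorm}, the defect $D=\ov b-b(\rho)$ formally solves $\partial_tD+\dv(Du)=F$, where
\begin{equation}\label{F}
F=-\big(\ov Q-Q(\rho)\big)\dv u-\big(\ov{Q\dv u}-\ov Q\dv u\big).
\end{equation}
For $\cL=-\mu\Delta-(\lambda+\mu)\nabla\dv$, the effective flux identity of {\sc Lions} gives
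\begin{equation}\label{lions}
(2\mu+\lambda)\big(\ov{Q\dv u}-\ov Q\dv u\big)=\ov{QP}-\ov Q\;\ov P.
\end{equation}
With $b=s\log s$ and $P$ increasing one finds $F\le0$, so no defect is created. If monotonicity fails only on a bounded interval, {\sc E.~Feireisl} \cite{Fe2} concludes by Gronwall's lemma. For a general $P$, the coefficient in that lemma is an unbounded function of $\rho$.

For anisotropic $\cL$, the right-hand side of \eqref{lions} becomes non-local. {\sc D.~Bresch} and {\sc C.~Burtea} \cite{BB1,BB2} recover a sign by taking $Q=P=as^\gamma$. They treat the quasi-stationary Stokes system and the stationary Navier--Stokes system, in regimes where $P(\rho_k)$ is bounded in $L^2$. No such bound is known for \eqref{NS}.

\section{Equations and main results}\label{s:results}

\subsection{Statements}

Throughout, $f\in L^\infty$, and $P$ is continuous on $[0,\infty)$ with
\begin{equation}\label{P}
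P(0)=0,\qquad C^{-1}s^\gamma-C\le P(s)\le Cs^\gamma+C.
\end{equation}
The potential energy is $H(s)=s\int_1^sP(\sigma)\sigma^{-2}d\sigma$. The initial data satisfy
\begin{equation}\label{data}
\rho_0\ge0,\quad\int\rho_0>0,\quad m_0=0\text{ on }\{\rho_0=0\},\quad E_0=\int\Big(\frac{|m_0|^2}{2\rho_0}+H(\rho_0)\Big)<\infty.
\end{equation}

\begin{defi}\label{def}
A weak solution of \eqref{NS} is a pair $(\rho,u)$ such that
\begin{itemize}
\item $0\le\rho\in C([0,T];L^\gamma_{\rm weak})$, $u\in L^2_tH^1_x$, $\rho|u|^2\in L^\infty_tL^1_x$ and $\rho u\in C([0,T];L^{2\gamma/(\gamma+1)}_{\rm weak})$, with $(\rho,\rho u)|_{t=0}=(\rho_0,m_0)$;
\item \eqref{NS}, and \eqref{renorm} with $\alpha=0$, hold in the sense of distributions;
\item for almost every $\tau\in(0,T)$,
\begin{equation}\label{energy}
\int\Big(\frac12\rho|u|^2+H(\rho)\Big)(\tau)+\int_0^\tau\langle\cL u,u\rangle\le E_0+\int_0^\tau\!\!\int\rho f\cdot u.
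\end{equation}
\end{itemize}
\end{defi}

The next two statements are Theorems 3.1 and 3.2 of \cite{BJ}.

\medskip
\noindent{\bf I) Isotropic viscosity and general pressure.}

\begin{theorem}\label{th1}
Let $\cL=-\mu\Delta-(\lambda+\mu)\nabla\dv$ with $\mu>0$ and $\lambda+2\mu/d\ge0$. Let $P$ be locally Lipschitz on $(0,\infty)$ and satisfy \eqref{P} and $|P'(s)|\le Cs^{\tilde\gamma-1}$, where
\[
\gamma>\big(\max(2,\tilde\gamma)+1\big)\frac d{d+2}.
\]
Then \eqref{NS} has a weak solution for all data satisfying \eqref{data}.
\end{theorem}

\noindent{\bf II) Anisotropic viscosity.}

\begin{theorem}\label{th2}
Let $\cL=-\dv(A(t)\nabla\,\cdot\,)-(\lambda+\mu)\nabla\dv$, where $A(t)=\mu\,{\rm Id}+\delta A(t)$ is smooth, symmetric and positive definite, $\mu>0$ and $\|\delta A\|_\infty<\lambda+2\mu/d$. Let $P$ be locally Lipschitz on $[0,\infty)$ with $P(0)=0$ and
\[
C^{-1}s^{\gamma-1}-C\le P'(s)\le Cs^{\gamma-1}+C,\qquad\gamma>\frac d2\Big(1+\frac1d+\sqrt{1+\frac1{d^2}}\Big).
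\]
There is a universal $C_\star>0$ such that, if $\|\delta A\|_\infty\le C_\star(2\mu+\lambda)$, then \eqref{NS} has a weak solution for all data satisfying \eqref{data}.
\end{theorem}

We have written out the positivity of $A$, which \cite{BJ} leaves to the context. It is equivalent here to the coercivity of the viscous operator, which is assumed in \cite[Section 2.1]{BJ} and used in \cite[Section 9.3]{BJ}. The bounds on $\delta A$ do not imply it when $\lambda/\mu$ is large.

\medskip
\noindent{\bf III) The statement that we prove.} Let $(\cL u)_i=-\sum_{j,l,m}a_{ij}^{lm}(t)\,\partial_l\partial_mu_j$, with real coefficients in $C^1([0,T])$. We assume that the matrix $\mathbb L_{ij}(t,\xi)=\sum_{l,m}a_{ij}^{lm}(t)\xi_l\xi_m$ satisfies, for some $c_0>0$,
\begin{equation}\label{ell}
\mathbb L(t,\xi)\eta\cdot\eta\ge c_0|\xi|^2|\eta|^2\qquad\text{for all }\xi,\eta\in\R^d,\ t\in[0,T].
\end{equation}
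By Plancherel's theorem this means that $\langle\cL v,v\rangle\ge c_0\int|\nabla v|^2$ for $v\in H^1(\Pi^d)$.

\begin{theorem}\label{th3}
Assume \eqref{ell}. Let $P$ be locally Lipschitz on $[0,\infty)$ and satisfy \eqref{P} with
\[
\gamma>\max\Big(\frac d2,\frac{3d}{d+2}\Big).
\]
Then \eqref{NS} has a weak solution for all data satisfying \eqref{data}.
\end{theorem}

\begin{proof}[Theorem \ref{th3} implies Theorems \ref{th1} and \ref{th2}]
In both cases $\mathbb L=(A\xi\cdot\xi)\,{\rm Id}+(\lambda+\mu)\,\xi\otimes\xi$ with $A>0$ and $\lambda+\mu\ge0$, so \eqref{ell} holds. In Theorem \ref{th1} we have $\gamma>3d/(d+2)>1$, and the lower bound on $P$ forces $\tilde\gamma\ge\gamma$. Thus $P'$ is bounded near $0$, and $\gamma>(\gamma+1)d/(d+2)$, which means $\gamma>d/2$. In Theorem \ref{th2} we have $\gamma>d$, and \eqref{P} follows by integration.
\end{proof}

\subsection{Comments and comparison with previous results}

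\noindent I) {\it Scope.} Theorem \ref{th3} needs neither the exponent $\tilde\gamma$ nor any smallness of the anisotropy, and it lowers the threshold on $\gamma$ in Theorem \ref{th2}. We have not found it in the literature. Our argument is qualitative, so it does not give the logarithmic modulus of continuity which \cite{BJ} records in a remark after Theorem 3.1. We also leave aside the heat-conducting extension discussed there.

\medskip
\noindent II) {\it Borrowed ideas.}
\begin{itemize}
\item The defect $\ov b-b(\rho)$, the effective flux and the pressure estimate are those of \cite{Li}. The approximation scheme is that of \cite{FNP}. For the description of density oscillations by Young measures, see \cite{Hi}.
\item The closest earlier arguments are \cite{Fe2} for the pressure and \cite{BB1,BB2} for the anisotropy. Choosing $Q$ close to $P$ and renormalizing the defect itself are ideas of \cite{BB1}. Two anisotropic effective fluxes are already discussed in \cite{BB2}.
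\item Our bound on $\Var(P)$ is the computation behind the oscillation defect measure of \cite{Fe1}, applied to truncations of the pressure instead of the density. A Young measure form of that computation for the density appears in \cite{LZ}.
\item Replacing $u_k$ by a smooth field in the inertial terms comes from the proof of \cite[Lemma 8.3]{BJ}. Lemma \ref{divcurl} is a variant of the div-curl lemma of {\sc F.~Murat} and {\sc L.~Tartar}; compare \cite{CDM}.
\item The logarithm in Proposition \ref{crit} is in the spirit of {\sc G.~Crippa} and {\sc C.~De~Lellis} \cite{CD}. As in \cite{BJ}, exceptional sets are measured by their mass rather than their volume.
\end{itemize}

\section{The compactness method}\label{s:method}

\subsection{The compactness criterion}

We measure the oscillations of the density by
\begin{equation}\label{V}
V=\int1\wedge(s-\rho)^2\,d\nu(s).
\end{equation}
The measure $\nu$ is a Dirac mass exactly where $V=0$. Since $\nu$ lives on $[0,\infty)$ and has mean $\rho$, we have $V=0$ on $\{\rho=0\}$. Strong convergence therefore amounts to $\rho V=0$, which the following proposition provides.

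\begin{prop}\label{crit}
Let $u\in L^2_tH^1_x$, let $0\le\rho\in L^2$ solve $\partial_t\rho+\dv(\rho u)=0$, and let $V\ge0$ be measurable. Assume that for every large $R$ there is $0\le a_R\in L^1$ with the following property. For every $\eps>0$ there are $D\in L^2$ and $F,\omega\in L^1$, with $\|\omega\|_{L^1}\le\eps$, such that
\begin{gather}
\partial_tD+\dv(Du)\le F,\qquad D|_{t=0}=0,\label{sub}\\
V\le D\quad\text{and}\quad F\le a_RD+\omega\qquad\text{a.e. on }\{\rho\le R\}.\label{loc}
\end{gather}
Then $\rho V=0$ almost everywhere.
\end{prop}

\begin{proof}
Let $\chi$ be a smooth cutoff with values in $[0,1]$, equal to $1$ on $[0,1/2]$ and to $0$ on $[1,\infty)$. Put $\zeta(s)=s\chi(s/R)$. For $\eps<1$ let $\Phi_\eps$ be the odd function with
\[
\Phi_\eps(z)=\frac1{|\log\eps|}\log\frac{1+z/\eps}{1+z}\qquad\text{for }z\ge0.
\]
It is $C^1$ and increasing, $|\Phi_\eps|\le1$, and $(\eps+|z|)\Phi_\eps'(z)\le1/|\log\eps|$. Moreover $\Phi_\eps(z)\to1$ as $\eps\to0$, for every $z>0$.

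Mollify both equations in $x$. By (C), with errors $o(1)$ tending to $0$ in $L^1$ as $h\to0$,
\[
(\partial_t+u\cdot\nabla)\rho^h=-\rho\dv u+o(1),\qquad(\partial_t+u\cdot\nabla)D^h\le F-D\dv u+o(1).
\]
For fixed $x$, the function $\rho^h$ is absolutely continuous in $t$. The function $D^h$ is the sum of an absolutely continuous function and a non-increasing one, and $D^h(0+)\le0$. As $\zeta\ge0$ and $\Phi_\eps'\ge0$, the chain rule applies to $\zeta(\rho^h)\Phi_\eps(D^h)$ and preserves the inequality. Multiply by $T-t$, integrate, and let $h\to0$:
\[
\iint\zeta(\rho)\Phi_\eps(D)\le\iint(T-t)\Big[\zeta(\rho)\Phi_\eps'(D)(F-D\dv u)+\Phi_\eps(D)\big(\zeta(\rho)-\rho\zeta'(\rho)\big)\dv u\Big].
\]
Now $\zeta\le R$, $\zeta$ vanishes beyond $R$, and $|\zeta-s\zeta'|\le Cs\mathbf 1_{s\ge R/2}$ with $C$ independent of $R$. So \eqref{loc} gives
\[
\iint\zeta(\rho)\Phi_\eps(V)\le\frac{TR}{|\log\eps|}\big(\|a_R\|_{L^1}+\|\dv u\|_{L^1}+1\big)+CT\iint_{\{\rho\ge R/2\}}\rho\,|\dv u|.
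\]
Let $\eps\to0$, and then $R\to\infty$. Since $\rho\dv u\in L^1$, we obtain $\iint_{\{V>0\}}\rho=0$.
\end{proof}

\subsection{An illustration: isotropic viscosity}

This subsection only shows the mechanism and is not used later. Grant the classical identities \eqref{F} and \eqref{lions}, with $\rho\in L^2$ and no initial defect. Take $b(s)=s^2$ on $[0,2R]$, continued by its tangent line, so that $Q(s)=(s\wedge2R)^2$. Where $\rho\le R$, subtracting the common tangent of $b$ and $Q$ at $\rho$ gives $V\le D$ and $|\ov Q-Q(\rho)|\le C_RD$. Next, for all $s,s'$,
\[
\big(Q(s)-Q(s')\big)\big(P(s)-P(s')\big)\ge-C_R\big(1\wedge(s-s')^2\big).
\]
Indeed the left-hand side vanishes unless $s\wedge s'\le2R$, and $P$ is locally Lipschitz and bounded below. Integration in $d\nu\,d\nu$ gives $\ov{QP}-\ov Q\,\ov P\ge-C_RV$. Hence $F\le C_R(1+|\dv u|)D$ on $\{\rho\le R\}$, and Proposition \ref{crit} applies with $\omega=0$.

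\section{The stability result}\label{s:stab}

Let $\rho_k\ge0$ and $u_k$ solve
\begin{align}
&\partial_t\rho_k+\dv(\rho_ku_k)=\alpha_k\Delta\rho_k,\qquad\rho_k|_{t=0}=\rho_k^0,\label{ck}\\
&\partial_t(\rho_ku_k)+\dv(\rho_ku_k\otimes u_k)+\cL u_k+\nabla\big(P(\rho_k)+\pi_k\big)=f_k.\label{mk}
\end{align}
We assume that $\rho_k^0\to\rho^0$ in $L^1(\Pi^d)$, that $f_k$ is bounded in $L^1$, and that $\pi_k\to0$ in $L^r$ for some $r>1$. We also assume that, for some $p>\max(2,\gamma)$,
\begin{equation}\label{bounds}
\sup_k\Big(\|\rho_k\|_{L^\infty_tL^\gamma_x}+\|\rho_k\|_{L^p}+\|\rho_k|u_k|^2\|_{L^\infty_tL^1_x}+\|u_k\|_{L^2_tH^1_x}\Big)<\infty.
\end{equation}

\begin{theorem}\label{stab}
Assume \eqref{ell}, and let $P$ be locally Lipschitz on $[0,\infty)$ and satisfy \eqref{P} with $\gamma>d/2$. Suppose that either
\begin{itemize}
\item[i)] $\alpha_k=0$; or
\item[ii)] $0<\alpha_k\to0$, $\sqrt{\alpha_k}\,\nabla\rho_k$ is bounded in $L^2$, $\gamma>d$, and $P(s)$ is non-decreasing for large $s$.
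\end{itemize}
Then, along a subsequence, $\rho_k\to\rho$ strongly in $L^\gamma$, $u_k\wto u$ in $L^2_tH^1_x$, and
\begin{equation}\label{conv}
\rho_ku_k\wto\rho u,\qquad\rho_ku_k\otimes u_k\wto\rho u\otimes u\qquad\text{in }L^r\text{ for some }r>1.
\end{equation}
\end{theorem}

\section{A technical lemma}\label{s:tech}

The next lemma replaces the commutator estimates in the usual proof of \eqref{lions}.

\begin{lemma}\label{divcurl}
Let $1<r<2$. Let $G_k\wto G$ in $L^r$ and $g_k\wto g$ weakly-$*$ in $L^\infty$, and let $J_k$ be bounded in $L^r$. If $\nabla_xG_k$ and $S_k=\partial_tg_k+\dv J_k$ are precompact in $W^{-1,r}$, then $g_kG_k\wto gG$ in $L^r$.
\end{lemma}

\begin{proof}
Pass to a subsequence and subtract the weak limits of $G_k$, $g_k$ and $J_k$. Then multiply $(g_k,J_k)$ by a test function, and $G_k$ by a cutoff equal to $1$ on its support. We may thus assume that all functions have a fixed compact support in $\R\times\Pi^d$, and that $G_k$, $\nabla G_k$ and $S_k$ tend to $0$ in $W^{-1,r}$. We must show that $\iint g_kG_k\to0$.

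For $\eps>0$ let $\Lambda=(1-\Delta-\eps^2\partial_t^2)^{-1}$. Then
\[
\iint g_kG_k=\iint g_k\big(\Lambda G_k-\dv\Lambda\nabla G_k\big)-\iint G_kh_k,\qquad h_k=\eps^2\partial_t^2\Lambda g_k.
\]
For fixed $\eps$ the first term tends to $0$, because $\Lambda$ maps $W^{-1,r}$ to $W^{1,r}$. For the second term write
\[
h_k=\eps^2\partial_t\Lambda S_k-\eps\,(\eps\partial_t\dv\Lambda)J_k.
\]
By (A) and a rescaling of time, $\eps\partial_t\dv\Lambda$ and $\eps^2\partial_t^2\Lambda$ are bounded on $L^m$, $1<m<\infty$, uniformly in $\eps$. Hence $\limsup_k\|h_k\|_{L^r}\le C\eps$ and $\|h_k\|_{L^{2r'}}\le C$, where $r'=r/(r-1)$. By interpolation $\limsup_k\|h_k\|_{L^{r'}}\le C\eps^\kappa$ for some $\kappa>0$. Let $\eps\to0$.
\end{proof}

\section{Proof of Theorem \ref{stab}}\label{s:proof}

As $\gamma>d/2$, we can fix $q$ with $1/q>1/2-1/d$ and $1/\gamma+2/q<1$. Then $H^1_x\subset L^q_x$. Define $r_0\in(1,2)$ by $1/r_0=1/2+1/(2\gamma)+1/q$. H\"older's inequality gives
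\begin{equation}\label{holder}
\big\|\rho_k(1+|u_k|)\,w\big\|_{L^{r_0}}\le C\|w\|_{L^2_tH^1_x}.
\end{equation}
Fix $r>1$ smaller than $r_0$, $p/\gamma$ and $1+1/d$, and such that $\pi_k\to0$ in $L^r$.

Let $\cC$ be the space of continuous functions on $[0,\infty)$ which are constant for large $s$. It is separable for the uniform norm, and it contains $P\wedge M$ for every $M$. We extract a subsequence such that $u_k\wto u$ in $L^2_tH^1_x$, $\rho_k$ has a Young measure $\nu$ with mean $\rho\in L^p$, and $g(\rho_k)\dv u_k\wto\ov{g\dv u}$ in $L^2$ for every $g\in\cC$.

If $b'$ is bounded and Lipschitz, \eqref{renorm} holds for $\rho_k$; note that in case ii) we have $\rho_ku_k\in L^2$ because $\gamma>d$. By (B),
\begin{equation}\label{Hm1}
b(\rho_k)\to\ov b\ \text{ in }L^2_tH^{-1}_x,\qquad b(\rho_k)u_k\to\ov b\,u\ \text{ against smooth test functions}.
\end{equation}
By uniform approximation this also holds for $b\in\cC$. The choice $b(s)=s$ gives the first limit in \eqref{conv}. Thus $\rho$ solves the continuity equation with datum $\rho^0$, and it is renormalized by (C). Next, $\rho_ku_k$ is bounded in $L^2_tL^m_x$ with $1/m=1/\gamma+1/q<1/2+1/d$. So (B), \eqref{mk} and \eqref{holder} give the second limit in \eqref{conv}. It remains to prove that $\rho V=0$, with $V$ as in \eqref{V}.

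\subsection{The control on the effective fluxes}

\begin{lemma}\label{Wk}
The sequence $W_k=\cL u_k+\nabla P(\rho_k)$ is precompact in $W^{-1,r}$.
\end{lemma}

\begin{proof}
Let $v$ be smooth with $\|v-u\|_{L^2_tH^1_x}\le\eps\le1$. Put $X_k=\rho_k(u_k-v)$ and $Y_k=X_k\otimes u_k$. By \eqref{ck} and \eqref{mk},
\[
W_k=\big[f_k-\rho_k(\partial_tv+u_k\cdot\nabla v)\big]-\big[\nabla\pi_k+\alpha_kv\Delta\rho_k\big]-\big[\partial_tX_k+\dv Y_k\big].
\]
The first bracket is bounded in $L^1$, hence precompact in $W^{-1,r}$. The second tends to $0$ in $W^{-1,r}$. By \eqref{conv},
\[
\iint\rho_k|u_k-v|^2\longrightarrow\iint\rho|u-v|^2\le C\eps^2,
\]
so $\limsup_k\|(X_k,Y_k)\|_{L^1}\le C\eps$ by the Cauchy--Schwarz inequality. Interpolation with \eqref{holder} gives $\limsup_k\|(X_k,Y_k)\|_{L^r}\le C\eps^\kappa$ for some $\kappa>0$. The third bracket therefore has norm $O(\eps^\kappa)$ in $W^{-1,r}$ for large $k$. As $\eps$ is arbitrary, $(W_k)$ is totally bounded.
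\end{proof}

Let $B=-\dv\cL^{-1}\nabla$. Its symbol $\xi\cdot\mathbb L(t,\xi)^{-1}\xi$ is real, even and homogeneous of degree $0$. With $\eta=\mathbb L^{-1}\xi$, \eqref{ell} gives $\xi\cdot\eta\ge c_0(\xi\cdot\eta)^2$. Hence $B$ is symmetric on $L^2$ and
\begin{equation}\label{B}
0\le B\le1/c_0.
\end{equation}
We use two effective fluxes. In the isotropic case they are proportional, up to their spatial means:
\[
G_k^1=P(\rho_k)+Z_k\quad\text{with }Z_k=\Delta^{-1}\dv\cL u_k,\qquad\qquad G_k^2=\dv u_k-BP(\rho_k).
\]
Both converge weakly in $L^r$, and $Z_k$ is bounded in $L^2$. Their gradients are $\nabla\Delta^{-1}\dv W_k$ and $\nabla\dv\cL^{-1}W_k$, which are precompact in $W^{-1,r}$ by (A) and Lemma \ref{Wk}. If $g\in\cC$ is smooth, then $J_k=g(\rho_k)u_k-\alpha_k\nabla g(\rho_k)$ is bounded in $L^2$, and $\partial_tg(\rho_k)+\dv J_k$ is bounded in $L^1$ by \eqref{renorm}. So Lemma \ref{divcurl} applies. With the notation $[g]_k=g(\rho_k)-\ov g$, it gives
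\begin{equation}\label{flux}
[g]_k\,G_k^1\wto0,\qquad[g]_k\,G_k^2\wto0\qquad\text{in }L^r.
\end{equation}
By uniform approximation, \eqref{flux} holds for every $g\in\cC$.

\subsection{The coupling with the pressure law}

The following lemma is our substitute for \eqref{lions}.

\begin{lemma}\label{var}
We have $\Var(P)\in L^1$. For every $g\in\cC$,
\begin{equation}\label{key}
\ov{g\dv u}-\ov g\dv u\ge-\frac1{4c_0}\Var(P-g)\qquad\text{a.e.}
\end{equation}
\end{lemma}

\begin{proof}
Let $h=P\wedge M\in\cC$. Since $(h(s)-h(s'))^2\le(h(s)-h(s'))(P(s)-P(s'))$, we have $\Var(h)\le\ov{hP}-\ov h\,\ov P$. The first flux gives
\[
\iint\Var(h)\le\lim_k\iint[h]_kP(\rho_k)=-\lim_k\iint[h]_kZ_k\le\sup_k\|Z_k\|_{L^2}\Big(\iint\Var(h)\Big)^{1/2}.
\]
Thus $\iint\Var(P\wedge M)$ is bounded uniformly in $M$, and $\Var(P)\in L^1$ by monotone convergence.

Now let $\varphi\in C_c^\infty(\Omega_T)$. The second flux gives
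\[
I:=\iint\varphi^2\big(\ov{g\dv u}-\ov g\dv u\big)=\lim_k\iint\varphi^2[g]_k\,B[P]_k.
\]
Since $P(\rho_k)$ is bounded in $L^{p/\gamma}$ and $r<p/\gamma$, we have $\sup_k\|[P]_k-[h]_k\|_{L^r}\to0$ as $M\to\infty$. We may therefore replace $[P]_k$ by $[h]_k$, with an error $o_M(1)$ which is uniform in $k$.

The symbol of $B$ satisfies $|B(t,\xi)-B(t,\xi')|\le C|\xi-\xi'|/(1+|\xi'|)$ on $\mathbb Z^d$. So the commutator $\varphi B-B\varphi$ is bounded from $L^2_tH^{-1}_x$ to $L^2$, and by \eqref{Hm1} it sends $[h]_k$ to $0$ in $L^2$. Finally, \eqref{B} and polarization give $\iint X\,BY\ge-\frac1{4c_0}\|X-Y\|_{L^2}^2$ for $X,Y\in L^2$. Hence
\[
I\ge\liminf_k\iint\big(\varphi[g]_k\big)\,B\big(\varphi[h]_k\big)-o_M(1)\ge-\frac1{4c_0}\iint\varphi^2\Var(h-g)-o_M(1).
\]
Let $M\to\infty$, using dominated convergence and $\Var(P)\in L^1$. As $\varphi$ is arbitrary, \eqref{key} follows.
\end{proof}

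\subsection{The choice of the renormalization}

We want $Q$ to equal $s^2$ for $s\le2R$, and to follow $P$ where $P$ is large. Let $R\ge1$, $N=\max_{[0,2R]}P$ and $M\ge N$. Define
\[
g=P\wedge M-P\wedge N,\qquad Q(s)=(s\wedge2R)^2+g(s),\qquad b(s)=s\int_0^s\frac{Q(\sigma)}{\sigma^2}\,d\sigma.
\]
The function $g$ is non-negative and vanishes on $[0,2R]$, where $b=Q=s^2$. Moreover $Q\in\cC$ is Lipschitz, $sb'-b=Q$ and $b''=Q'/s$. So $b'$ is bounded and Lipschitz. In case ii) we take $R$ so large that $P$ is non-decreasing on $[2R,\infty)$; then $Q$ is non-decreasing and $b$ is convex. Below, $C_R$ never depends on $M$.

\begin{lemma}\label{breg}
Let $0\le z\le R$ and $\ell_z(s)=2zs-z^2$. For all $s\ge0$,
\[
1\wedge(s-z)^2\le b(s)-\ell_z(s),\qquad|Q(s)-\ell_z(s)|\le C_R\big(b(s)-\ell_z(s)\big).
\]
\end{lemma}

\begin{proof}
For $s\le2R$, both $b-\ell_z$ and $Q-\ell_z$ equal $(s-z)^2$. For $s>2R$, since $s\int_{s/2}^s\sigma^{-2}d\sigma=1$,
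\[
b(s)-\ell_z(s)=(2R-z)(2s-2R-z)+s\int_0^s\frac{g(\sigma)}{\sigma^2}\,d\sigma\ge\frac{Rs}2+\min_{[s/2,s]}g\ge1.
\]
On the other hand $|Q(s)-\ell_z(s)|\le C_Rs+g(s)$. By \eqref{P}, $(P(s)-N)_+\le C_R\big(1+(P(\sigma)-N)_+\big)$ for $\sigma\in[s/2,s]$. As $g=(P-N)_+\wedge(M-N)$, this gives $g(s)\le C_R\big(1+\min_{[s/2,s]}g\big)$.
\end{proof}

\subsection{Conclusion of the proof}

Put $D=\ov b-b(\rho)\in L^2$. Pass to the limit in \eqref{renorm} for $\rho_k$, using \eqref{Hm1} and, in case ii), $b''\ge0$. Subtract \eqref{renorm} for $\rho$. Since $b(\rho_k^0)\to b(\rho^0)$ in $L^1(\Pi^d)$, we obtain \eqref{sub}, with $F\in L^2$ given by \eqref{F}.

On $\{\rho\le R\}$ we have $\int\ell_\rho\,d\nu=\rho^2=b(\rho)=Q(\rho)$. Integrating Lemma \ref{breg} with $z=\rho$ against $\nu$, we find there
\[
V\le D,\qquad|\ov Q-Q(\rho)|\le C_RD.
\]
Next, $P-Q=(P-M)_++h_R$, where $h_R(s)=P(s)\wedge N-(s\wedge2R)^2$ is bounded, Lipschitz and independent of $M$. Hence
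\[
\Var(h_R)\le\int\big(h_R(s)-h_R(\rho)\big)^2d\nu(s)\le C_RV.
\]
Applying \eqref{key} to $Q$, we conclude that
\[
F\le C_R\big(1+|\dv u|\big)D+\frac1{2c_0}\Var\big((P-M)_+\big)\qquad\text{on }\{\rho\le R\}.
\]
Since $\Var(P)\in L^1$, the last term tends to $0$ in $L^1$ as $M\to\infty$, by dominated convergence. Proposition \ref{crit} gives $\rho V=0$. So $\nu$ is a Dirac mass almost everywhere, and $\rho_k\to\rho$ in $L^\gamma$ by (D). \qed

\section{Proof of Theorem \ref{th3}: Approximate sequences}\label{s:approx}

What remains is the standard construction of \cite{Li,FNP}. We go through it because $\cL$ and $P$ are more general here. Fix $\beta>\max(4,d,\gamma+1)$, and for $0<\delta<1$ let
\[
P_\delta(s)=P^\flat_\delta(s)+\delta s^\beta,\qquad P^\flat_\delta(s)=P(s\wedge\delta^{-1}).
\]
Define $H_\delta$ and $H_\delta^\flat$ from $P_\delta$ and $P_\delta^\flat$ as $H$ is defined from $P$. Since $s^\gamma\le\delta s^\beta$ for $s\ge1/\delta$, we have, uniformly in $\delta$,
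\begin{equation}\label{Pd}
\begin{gathered}
|P_\delta-P|\le C\delta s^\beta,\qquad|H_\delta-H|\le C\delta(1+s^\beta),\qquad|H|\le C(1+s^\gamma),\\
C^{-1}(s^\gamma+\delta s^\beta)-C\le P_\delta,\,H_\delta\le C(s^\gamma+\delta s^\beta)+C.
\end{gathered}
\end{equation}
By \eqref{P} and \eqref{data}, $\rho_0\in L^\gamma(\Pi^d)$. Choose smooth data $\rho^0_\delta>0$ and $u_\delta^0$ such that
\[
\rho^0_\delta\to\rho_0\ \text{ in }L^\gamma_x,\qquad\delta\int(\rho_\delta^0)^\beta\to0,\qquad\sqrt{\rho_\delta^0}\,u_\delta^0\to\frac{m_0}{\sqrt{\rho_0}}\ \text{ in }L^2_x.
\]
With these data, and $0\le\alpha<1$, consider
\begin{equation}\label{reg}
\left\{\begin{aligned}
&\partial_t\rho+\dv(\rho u)=\alpha\Delta\rho,\\
&\partial_t(\rho u)+\dv(\rho u\otimes u)+\cL u+\nabla P_\delta(\rho)=\rho f-\alpha(\nabla\rho\cdot\nabla)u.
\end{aligned}\right.
\end{equation}
The mass is conserved. The mean $\langle u\rangle$ of $u$ satisfies $\langle u\rangle\int\rho=\int\rho u-\int\rho(u-\langle u\rangle)$. By the Sobolev--Poincar\'e inequality,
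\begin{equation}\label{poinc}
\|u\|_{H^1_x}\le C\big(\|\nabla u\|_{L^2_x}+\|\rho u\|_{L^1_x}\big),
\end{equation}
where $C$ depends only on a lower bound for the mass and an upper bound for $\|\rho\|_{L^\gamma_x}$.

\subsection{The regularized system}

\begin{lemma}\label{galerkin}
For $\alpha>0$, system \eqref{reg} has a solution in the sense of distributions with $0\le\rho\in L^{\beta+1}$ such that, for almost every $\tau$,
\begin{equation}\label{E1}
\Big[\int\frac12\rho|u|^2+\frac{\delta\rho^\beta}{\beta-1}\Big]_0^\tau+\int_0^\tau\langle\cL u,u\rangle\le\int_0^\tau\!\!\int\big(P^\flat_\delta(\rho)\dv u+\rho f\cdot u\big),
\end{equation}
and, with $C_\delta$ independent of $\alpha$,
\begin{equation}\label{B1}
\|\rho\|_{L^\infty_tL^\beta_x}+\|\rho|u|^2\|_{L^\infty_tL^1_x}+\|u\|_{L^2_tH^1_x}+\sqrt\alpha\,\|\nabla\rho\|_{L^2}\le C_\delta.
\end{equation}
\end{lemma}

\begin{proof}
Let $X_n$ be the space of trigonometric polynomial vector fields of degree at most $n$, and $\mathbb P_n$ the orthogonal projection on $X_n$. For $u\in C([0,\tau];X_n)$, the first equation of \eqref{reg} is linear and parabolic. Its classical solution $\rho[u]$ satisfies
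\begin{equation}\label{max}
\|\log\rho[u](t)\|_{L^\infty_x}\le\|\log\rho_\delta^0\|_{L^\infty_x}+\int_0^t\|\dv u\|_{L^\infty_x}.
\end{equation}
On bounded sets, the map $u\mapsto\rho[u]\in C([0,\tau];H^1_x)$ is Lipschitz with constant $O(\sqrt\tau)$. By \eqref{max}, the map $v\mapsto\mathbb P_n(\rho v)$ is invertible on $X_n$. The momentum equation, projected on $X_n$ and integrated in time from $u(0)=\mathbb P_nu_\delta^0$, is thus a fixed point problem for a contraction when $\tau$ is small. Call its solution $(\rho_n,u_n)$.

Testing with $u_n$ gives equality in \eqref{E1}, with the extra term $\alpha\delta\beta\int_0^\tau\!\int\rho_n^{\beta-2}|\nabla\rho_n|^2$ on the left. We also have
\begin{equation}\label{L2}
\Big[\int\rho_n^2\Big]_0^\tau+2\alpha\int_0^\tau\!\!\int|\nabla\rho_n|^2=-\int_0^\tau\!\!\int\rho_n^2\dv u_n.
\end{equation}
As $P_\delta^\flat$ is bounded and $\beta\ge4$, these identities, \eqref{ell}, Gronwall's lemma and \eqref{poinc} give \eqref{B1} uniformly in $n$ and $\alpha$. For fixed $n$, \eqref{max} then bounds $\rho_n$ from above and below. So $u_n$ stays bounded in $X_n$, and the solution extends to $[0,T]$.

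Let $n\to\infty$ along a subsequence. The functions $\rho_n^{\beta/2}$ are bounded in $L^\infty_tL^2_x\cap L^2_tH^1_x\subset L^{2+4/d}$, so $\rho_n$ is bounded in $L^{\beta+2}$. By (B) and the bound on $\nabla\rho_n$, we get $\rho_n\to\rho$ in $L^2$, hence in $L^{\beta+1}$. Since $\beta>d$, $\rho_nu_n\wto\rho u$ in $L^2$, and (B) gives $\rho_nu_n\otimes u_n\to\rho u\otimes u$ against smooth test functions.

The limit $\rho$ lies in $L^2_tH^1_x\cap H^1_tH^{-1}_x$ and solves the first equation, so it also satisfies \eqref{L2}. The right-hand side of \eqref{L2} converges. Hence $(\rho_n(T),\sqrt{2\alpha}\,\nabla\rho_n)$ converges weakly together with its $L^2$ norm, and so $\nabla\rho_n\to\nabla\rho$ in $L^2$. We can now pass to the limit in every term of \eqref{reg}. For \eqref{E1}, integrate against a non-negative test function of $\tau$; the viscous term is weakly lower semicontinuous, and all other terms converge.
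\end{proof}

\subsection{The gain of integrability}

\begin{lemma}\label{gain}
Let $(\rho,u)$ solve \eqref{reg} with $0\le\rho\in L^{\beta+1}$. Let $0<\theta\le1$ and $1+\theta<2\Gamma/d$, with $\theta=1$ if $\alpha>0$. Assume that
\[
\|\rho\|_{L^\infty_tL^\Gamma_x}+\|P_\delta(\rho)\|_{L^1}+\|\rho|u|^2\|_{L^\infty_tL^1_x}+\|u\|_{L^2_tH^1_x}+\|\alpha\nabla\rho\|_{L^2}\le K.
\]
Then $\iint(\rho^{\gamma+\theta}+\delta\rho^{\beta+\theta})\le C(K)$, uniformly in $\alpha$ and $\delta$.
\end{lemma}

\begin{proof}
Let $g=(1+\rho)^\theta$ and $\phi=\nabla\Delta^{-1}g$. As $\Gamma/\theta>d$, the field $\phi$ is bounded in $L^\infty_tW^{1,\Gamma/\theta}_x\subset L^\infty$. Choose $q$ with $1/q>1/2-1/d$ and $(1+\theta)/\Gamma+2/q<1$. Put $1/l=\theta/\Gamma+1/q$ and $1/m=1/\Gamma+1/q$, so that $1/l+1/m<1$. By \eqref{renorm},
\[
\partial_t\phi=-\nabla\Delta^{-1}\dv(gu)+\nabla\Delta^{-1}(\tilde g\dv u)+\alpha\nabla\rho,\qquad0\le\tilde g\le g.
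\]
The first two terms are bounded in $L^2_tL^l_x$, by (A) and Sobolev's inequality. The momentum $\rho u$ is bounded in $L^2_tL^m_x$, and $m=l>2$ when $\alpha>0$. Hence $\rho u\cdot\partial_t\phi$ is bounded in $L^1$. So is $\rho|u|^2|\nabla\phi|$, by the choice of $q$.

Let $\psi\in C_c^\infty(0,T)$ with $0\le\psi\le1$ and $\int|\psi'|\le2$. The bounds above and $\rho\in L^{\beta+1}$ allow us to test the momentum equation with $\psi\phi$, by mollification:
\begin{align*}
\iint\psi P_\delta(\rho)\big(g-\langle g\rangle\big)={}&\int_0^T\psi\langle\cL u,\phi\rangle-\iint\rho u\cdot\partial_t(\psi\phi)-\iint\psi\,\rho u\otimes u:\nabla\phi\\
&-\iint\psi\big(\rho f-\alpha(\nabla\rho\cdot\nabla)u\big)\cdot\phi.
\end{align*}
The right-hand side and the term containing the spatial mean $\langle g\rangle$ are bounded by $C(K)$. Let $\psi\uparrow1$ and use \eqref{Pd}.
\end{proof}

\subsection{Removing the diffusion}

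Fix $\delta$ and let $\alpha\to0$ in the solutions of Lemma \ref{galerkin}. Lemma \ref{gain}, with $\Gamma=\beta$ and $\theta=1$, bounds the densities in $L^{\beta+1}$. The pressure $P_\delta$ is increasing for $s\ge1/\delta$, and $\rho f-\alpha(\nabla\rho\cdot\nabla)u$ is bounded in $L^1$. So case ii) of Theorem \ref{stab} applies, with $(P_\delta,\beta,\beta+1)$ in place of $(P,\gamma,p)$ and with $\pi_k=0$. By \eqref{B1}, the terms containing $\alpha$ tend to $0$. The limit thus solves \eqref{reg} with $\alpha=0$, has $\rho\in L^{\beta+1}$, and satisfies \eqref{E1} by the same semicontinuity argument as before.

Apply \eqref{renorm} to $b(s)=H_\delta^\flat(s+\eps)$. Since $|b'|\le C_\delta(1+|\log\eps|)$, the function $sb'-b=P^\flat_\delta(s+\eps)-\eps b'$ tends uniformly to $P_\delta^\flat$ as $\eps\to0$. Hence $[\int H_\delta^\flat(\rho)]_0^\tau=-\int_0^\tau\!\int P_\delta^\flat(\rho)\dv u$ for almost every $\tau$. Adding this to \eqref{E1}, and using the conservation of mass, we get
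\begin{equation}\label{E2}
\Big[\int\frac12\rho|u|^2+H_\delta(\rho)\Big]_0^\tau+\int_0^\tau\langle\cL u,u\rangle\le\int_0^\tau\!\!\int\rho f\cdot u.
\end{equation}

\subsection{Removing the artificial pressure: End of proof}

Call these solutions $(\rho_\delta,u_\delta)$. Their initial energies tend to $E_0$, and their masses tend to $\int\rho_0>0$. By \eqref{E2}, \eqref{Pd}, Gronwall's lemma and \eqref{poinc}, the quantity $\rho_\delta^\gamma+\delta\rho_\delta^\beta+\rho_\delta|u_\delta|^2$ is bounded in $L^\infty_tL^1_x$ and $u_\delta$ is bounded in $L^2_tH^1_x$. The assumption on $\gamma$ allows us to choose $\theta$ with
\[
\max(0,2-\gamma)<\theta<\min(1,2\gamma/d-1).
\]
Lemma \ref{gain}, with $\Gamma=\gamma$, bounds $\rho_\delta$ in $L^p$ for $p=\gamma+\theta>\max(2,\gamma)$. It also gives
\[
\iint(\delta\rho_\delta^\beta)^{1+\theta/\beta}\le C\delta^{\theta/\beta}.
\]
By \eqref{Pd}, both $\pi_\delta=P_\delta(\rho_\delta)-P(\rho_\delta)$ and $H_\delta(\rho_\delta)-H(\rho_\delta)$ therefore tend to $0$ in $L^{1+\theta/\beta}$.

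Case i) of Theorem \ref{stab} now applies along a sequence $\delta\to0$. It gives \eqref{conv} and $\rho_\delta\to\rho$ in $L^\gamma$, whence $P_\delta(\rho_\delta)\to P(\rho)$ and $H_\delta(\rho_\delta)\to H(\rho)$ in $L^1$. So $(\rho,u)$ solves \eqref{NS} with data $(\rho_0,m_0)$, and \eqref{E2} yields \eqref{energy}. The density is renormalized because $\rho\in L^2$. Finally, $\rho\in L^\infty_tL^\gamma_x$ and $\rho u\in L^\infty_tL^{2\gamma/(\gamma+1)}_x$, and by \eqref{NS} their Fourier coefficients are absolutely continuous in time. This gives the weak continuity required in Definition \ref{def}, and proves Theorem \ref{th3}, hence Theorems \ref{th1} and \ref{th2}. \qed

\end{document}
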